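\documentclass[11pt]{article}

\usepackage[letterpaper,margin=1.00in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{framed}
\usepackage{enumitem}
\setlist{noitemsep,topsep=3pt,parsep=3pt,partopsep=3pt}
\usepackage{xspace}
\usepackage[colorlinks=true,linkcolor=red,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\eps}{\varepsilon}
\newcommand{\congest}{$\mathsf{CONGEST}$\xspace}
\newcommand{\local}{$\mathsf{LOCAL}$\xspace}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\cost}{\operatorname{cost}}
\newcommand{\tO}{\widetilde{O}}
\renewcommand{\paragraph}[1]{\vspace{0.15cm}\noindent {\bf #1}:}

\begin{document}

\title{Deterministic Distributed Coloring of Sparse Graphs\\ in Logarithmic Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A graph of arboricity $\alpha$ has a proper coloring with $2\alpha$ colors. The deterministic $O(\log n)$-round distributed algorithm of Barenboim and Elkin [PODC'08] uses $O(\alpha^2)$ colors, and Open Problem 11.11 of their book asks whether significantly fewer colors are possible in deterministic $O(\log n)$ time. Ghaffari and Lymouri [DISC'17] answered the randomized version of this question.

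\medskip
We answer the deterministic question. For all constants $\eps,\eta>0$, we give deterministic algorithms with $O(\log n)$-bit messages that color every $n$-node graph of arboricity $\alpha$
\begin{itemize}[leftmargin=1.2cm]
\item with $O(\alpha^{1+\eps})$ colors in $O(\log n)$ rounds, or
\item with $\lceil(2+\eta)\alpha\rceil$ colors in $O(\log\alpha\cdot(\log\log\alpha)^3\cdot\log n)$ rounds.
\end{itemize}
The hidden constants do not depend on $\alpha$. The earlier bounds for these two tasks were $O(\log\alpha\cdot\log n)$, by Barenboim and Elkin [PODC'10], and $O(\log^3\alpha\cdot\log n)$, by Ghaffari and Kuhn [FOCS'21]. On general graphs of maximum degree $\Delta$, we obtain $O(\Delta^{1+\eps})$ colors in $O(\log n)$ rounds and $\lceil(1+\eta)\Delta\rceil$ colors in $\tO(\log\Delta)\cdot\log n$ rounds. The main tool is a deterministic substitute for choosing one of $q$ colors at random, whose round complexity is nearly linear in $\log q$.
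\end{abstract}

\section{Introduction and Related Work}\label{sec:intro}

In distributed graph coloring, the nodes of a network must choose colors so that neighbors differ, using few colors and few rounds of communication. In a sparse network, the natural number of colors is governed by the arboricity, which can be far below the maximum degree. The natural time budget is $O(\log n)$ rounds, since that much time is needed even to color a tree with a constant number of colors.

This paper shows that a deterministic algorithm can use an almost linear number of colors, as a function of the arboricity, within this budget. We first fix the definitions and describe earlier work, and then state the results.

\subsection{Definitions and Setup}

\paragraph{Graph Arboricity} The \emph{arboricity} of a graph $G=(V,E)$ is the least number of forests that cover $E$. We write $n=|V|$, we denote the maximum degree by $\Delta$, and we let $\alpha\in\{1,\dots,n\}$ be an upper bound on the arboricity.

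\paragraph{The Distributed Model} The graph $G$ is also the communication network. Its nodes have distinct $O(\log n)$-bit identifiers, and they know $n$ and $\alpha$ (or $\Delta$, in the results stated for $\Delta$). They exchange messages with their neighbors in synchronous rounds, and each must output its own color. Messages are unbounded in the \local model~\cite{Linial92} and have $O(\log n)$ bits in the \congest model~\cite{Peleg00}. All algorithms in this paper are deterministic, and all but the one in Section~\ref{sec:high} work in \congest.

\paragraph{Notation} We write $[x]=\{1,\dots,x\}$, and $\tO(x)$ stands for $x\cdot\poly(\log x)$. Logarithms inside asymptotic bounds are taken to be at least $1$. For a weight function $c$ and a set $S$, we write $c(S)$ for the total weight of $S$. An edge is \emph{monochromatic} if its endpoints have the same color, and a coloring with no such edge is \emph{proper}.

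\subsection{Known Results and Open Problems}

\paragraph{Existential Aspects and Lower Bounds} Greedy coloring along a degeneracy order uses at most $2\alpha$ colors, and the clique on $2\alpha$ nodes needs that many. A distributed algorithm that uses $\poly(\alpha)$ colors needs $\Omega(\log n/\log\alpha)$ rounds~\cite{Linial92,BE10}.

\paragraph{Known Deterministic Algorithms for Arboricity-Dependent Coloring} Barenboim and Elkin~\cite{BE10} obtained $O(\alpha^2)$ colors in $O(\log n)$ rounds, and $\lfloor(2+\eta)\alpha\rfloor+1$ colors in $O(\alpha\log n)$ rounds. They later obtained $O(\alpha^{1+\eps})$ colors in $O(\log\alpha\cdot\log n)$ rounds~\cite{BE11}. This also gave the first deterministic $O(\Delta^{1+\eps})$-coloring in polylogarithmic time. Following work of Kuhn~\cite{Kuhn20}, Ghaffari and Kuhn~\cite{GK21} obtained $(2+\eta)\alpha$ colors in $O(\log^3\alpha\cdot\log n)$ rounds, using a technique known as \emph{local rounding}. For large $\alpha$, one can get $\tO(\log^2 n)$ rounds in \local by first splitting the graph into parts of logarithmic arboricity, with a random split that is derandomized through network decomposition~\cite{GHK18,RG20,GG24}.

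\paragraph{Known Deterministic Algorithms for Degree-Dependent Coloring} A $(\Delta+1)$-coloring can be computed in $O(\log^2\Delta\cdot\log n)$ rounds of \congest~\cite{GK21} and in $\tO(\log^{5/3}n)$ rounds of \local~\cite{GG24}. Fuchs and Kuhn~\cite{FK26} recently achieved $O(\sqrt{\Delta}+\log^*n)$ rounds in both models, and their paper surveys the area.

\paragraph{Known Randomized Algorithms} Ghaffari and Lymouri~\cite{GL17} showed that, with high probability, $O(\log n)$ rounds suffice for $O(\alpha\log\alpha)$ colors, and also for $(2+\eta)\alpha+O(\log n\log\log n)$ colors. They obtained $O(\alpha)$ colors in $O(\log n\cdot\min\{\log\alpha,\log\log n\})$ rounds.

\paragraph{Open Problem} Open Problem 11.11 in the book of Barenboim and Elkin~\cite{BE13} asks for a coloring with significantly fewer than $\alpha^2$ colors in deterministic $O(\log n)$ time. This problem motivated~\cite{GL17}, which settled its randomized version. To our knowledge, the deterministic problem has remained open, and no deterministic $O(\log n)$-round algorithm was known even for $O(\Delta^{1.99})$-coloring graphs of arbitrary maximum degree $\Delta$.

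\subsection{Our Contribution}

We solve the open problem, as one end of a trade-off between colors and time.

\begin{theorem}\label{thm:main}
Fix $\eta\in(0,1]$. There is a deterministic \congest algorithm that, given an $n$-node graph of arboricity at most $\alpha$ and an integer $q\ge(2+\eta)\alpha$, computes a proper $q$-coloring in
\[
O\big(\tau\cdot\log^3(2\tau)\cdot\log n\big)\text{ rounds},\qquad\text{where }\tau=\frac{\log q}{\log(q/\alpha)}.
\]
The hidden constant depends only on $\eta$. In particular, the algorithm computes
\begin{itemize}
\item an $O(\alpha^{1+\eps})$-coloring in $O(\log n)$ rounds, for every constant $\eps>0$, and
\item a $\lceil(2+\eta)\alpha\rceil$-coloring in $O(\log\alpha\cdot(\log\log\alpha)^3\cdot\log n)$ rounds.
\end{itemize}
\end{theorem}

The first item removes the factor $\log\alpha$ from the running time of~\cite{BE11}. The second improves on~\cite{GK21} by a factor of almost $\log^2\alpha$. The same algorithm applies to general graphs.

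\begin{theorem}\label{thm:degree}
For all constants $\eps,\eta>0$, there are deterministic \congest algorithms that compute a proper $O(\Delta^{1+\eps})$-coloring in $O(\log n)$ rounds, and a proper $\lceil(1+\eta)\Delta\rceil$-coloring in $O(\log\Delta\cdot(\log\log\Delta)^3\cdot\log n)$ rounds.
\end{theorem}

When messages are unbounded, combining our algorithm with a clustering of Ghaffari and Grunau~\cite{GG23} gives a bound below $\log^2 n$ for every arboricity.

\begin{theorem}\label{thm:local}
For every constant $\eta\in(0,1]$, there is a deterministic \local algorithm that computes a proper $\lceil(2+\eta)\alpha\rceil$-coloring in $\tO(\log^{5/3}n)$ rounds.
\end{theorem}

Our results do not give $O(\alpha)$ colors and deterministic $O(\log n)$ time simultaneously. Also, unlike those of~\cite{GK21}, they are for a common palette and do not cover list coloring.

\paragraph{The Method} We keep a coloring that need not be proper, and repeatedly recolor one endpoint of every monochromatic edge. Two ingredients make this fast.

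The first is a choice of positive integer edge weights with polynomial total weight (Section~\ref{sec:coloring}). Under these weights, recoloring at random would multiply the expected monochromatic weight by about $2\alpha/q$. Hence $O(\log n/\log(q/\alpha))$ repetitions would remove all monochromatic edges. For $q=\alpha^{1+\eps}$, this leaves us $O(\log q)$ rounds for each repetition.

The second is a deterministic replacement for the random choice (Section~\ref{sec:recolor}). Colors are chosen digit by digit, and the only loss against the random choice comes from neighbors that choose the same digit position at the same time. We give the nodes a recursive system of short delays that makes such coincidences rare. Measured against the random choice, we lose a factor $q^{\delta}$ in $O(\log q)$ rounds, or a factor $1+\delta$ in $O(\log q\cdot(\log\log q)^3)$ rounds, for any constant $\delta>0$. Local rounding~\cite{GK21,FGGKR23} spends $\Theta(\log^2q)$ rounds on the latter guarantee.

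\paragraph{Ideas from Earlier Work} Fixing a color piece by piece goes back to~\cite{BE11,Kuhn20,BKM20}. Controlling the weight of monochromatic edges by greedy choices along a weighted defective coloring is the approach of~\cite{KS18,GK21,FGGKR23}. Ghaffari and Grunau~\cite{GG23,GG24} exploit polynomial slack to make deterministic sampling fast, as we do for recoloring. Ghaffari and Kuhn~\cite{GK21} also use node weights to treat the layers of a sparse graph together. We let colored nodes lose their colors again, in the spirit of resampling algorithms~\cite{MT10}, and this allows the total weight to grow by only a constant factor per layer.

\section{Warm Up: Reviewing Three Known Tools}\label{sec:warmup}

\subsection{$H$-Partitions}

An \emph{$H$-partition} with degree $d$ and size $\ell$ is a partition of $V$ into layers $H_1,\dots,H_\ell$ in which each node of $H_i$ has at most $d$ neighbors in $H_i\cup\dots\cup H_\ell$. Each node knows its layer, as well as $d$ and $\ell$. We always assume $1\le d\le 3n$.

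\begin{lemma}[Barenboim and Elkin~\cite{BE10}, building on Linial~\cite{Linial92}]\label{lem:BE}
For every constant $\eta>0$, an $H$-partition with degree $\lfloor(2+\eta)\alpha\rfloor$ and size $O(\log n)$ can be computed in $O(\log n)$ rounds of \congest. Given any $H$-partition with degree $d$, a proper coloring with $O(d^2)$ colors can be computed in $O(\log^*n)$ rounds of \congest.
\end{lemma}

\subsection{Label Reduction}

A proper coloring with $K=O(d^2)$ colors will serve only to break symmetry. We call such auxiliary colors \emph{labels}. The next lemma shrinks the range of the labels, at the price of giving up on a few edges. It is the weighted form~\cite{KS18} of Kuhn's defective variant~\cite{Kuhn09} of Linial's color reduction.

In the next two lemmas, $F$ is a set of edges with nonnegative weights $c$. The endpoints of each edge of $F$ have different labels, and both know the two labels and the weight of the edge.

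\begin{lemma}[Label reduction]\label{lem:reduce}
Let $P$ be a prime power, and suppose that the labels lie in $[\min\{K,P^4\}]$. In one round, the nodes can choose and announce new labels in $[\min\{K,P^2\}]$ such that the edges of $F$ whose endpoints get the same new label have weight at most $\frac{3}{P}\,c(F)$. We say that these edges are \emph{dropped}.
\end{lemma}

\begin{proof}
If $K\le P^2$, the nodes keep their labels. Otherwise, each node $v$ reads its label as the coefficient vector of a polynomial $f_v$ of degree at most $3$ over $\mathbb{F}_P$. It picks the point $a\in\mathbb{F}_P$ that minimizes the weight of the edges $uv\in F$ with $f_u(a)=f_v(a)$, and its new label is $(a,f_v(a))$. Distinct polynomials of degree at most $3$ agree on at most three points. So the minimum is at most a $3/P$ fraction of the weight of the edges of $F$ at $v$, and these minima sum to at most $\frac{6}{P}\,c(F)$. A dropped edge is counted in the minimum of both its endpoints.
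\end{proof}

\subsection{The Greedy Sweep}

Besides edges, we will need one-sided constraints. A \emph{target} is a pair $(v,x)$ with a nonnegative weight, where $v$ is a node, called the \emph{owner}, and $x$ is a value that $v$ should avoid. For a set $F$ of edges, a multiset $T$ of targets, and an assignment $\varphi$ of values to nodes, define
\[
\cost(\varphi;F,T)=c\big(\{uv\in F:\varphi(u)=\varphi(v)\}\big)+c\big(\{(v,x)\in T:\varphi(v)=x\}\big).
\]

\begin{lemma}[Greedy sweep]\label{lem:sweep}
Suppose that the labels lie in $[N]$, and that each node knows its targets, whose values lie in $[r]$. In $N$ rounds, the nodes can choose and announce values $\varphi(v)\in[r]$ with $r\cdot\cost(\varphi;F,T)\le c(F)+c(T)$.
\end{lemma}

\begin{proof}
The nodes with label $h$ act in round $h$. Such a node considers its targets and its edges of $F$ to nodes with smaller labels, and picks the value that conflicts with the least weight among them. This is at most a $1/r$ fraction of their weight. Each edge and each target is considered by exactly one node.
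\end{proof}

\section{Deterministic Recoloring}\label{sec:recolor}

If the nodes of a set $A$ pick new colors at random from a palette of size $p$, each edge that touches $A$ becomes monochromatic with probability $1/p$. In this section, we come close to this guarantee deterministically.

A color is a string of $k=2^M$ digits, where $M\ge1$ and the $j$-th digit lies in $[r_j]$. The palette thus has size $p=r_1r_2\cdots r_k$. We allow $r_j=1$, so that shorter strings can be padded.

\begin{theorem}\label{thm:recolor}
Fix $\theta\in(0,1]$ and an integer $R\ge2$. Let $r_1,\dots,r_k\in[R]$, where $k=2^M=O(\log n)$, and let $m\in[M]$. Suppose that we are given nonnegative edge weights $c$, a proper coloring of $G$ with $K\le2^k$ labels, an arbitrary assignment of colors from the palette to the nodes, and a set $A\subseteq V$. Let $E_A$ be the set of edges with at least one endpoint in $A$. In $O(k\cdot m^3)$ rounds of \congest, the nodes of $A$ can choose new colors so that the monochromatic edges of $E_A$ have weight at most
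\[
\frac{\exp(\theta k/2^m)}{p}\cdot c(E_A).
\]
\end{theorem}

\paragraph{Algorithm Outline} The algorithm is recursive: it chooses the first half of the digits and then the second half. Suppose that each half loses a factor $1+z$ on edges, compared with the random choice, and loses nothing on targets. Together the halves then lose $(1+z)^2$, so the excess $z$ at least doubles with each level of the recursion.

To prevent this, we first split the nodes into an \emph{early} group and a \emph{late} group, so that about half of the edge weight runs between the groups. For a late node, the color of an early neighbor is just a target. Hence only half of the edge weight suffers a loss, and the excess becomes about
\[
\tfrac12\big((1+z)^2-1\big)=z+z^2/2 .
\]
If $z$ starts at a small multiple of $1/m$, it stays $O(1/m)$ for $m$ levels.

Running the two groups one after the other would double the time at each level. However, a late node needs the $j$-th digit of an early neighbor only when it chooses its own $j$-th digit. So the two groups can run concurrently, with a short delay between them.

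Finally, we reduce the labels once at each level of the recursion. A dropped edge is ignored only during the current call. A call that chooses few digits can therefore afford to drop more weight, and this is why a single round of label reduction per call is enough.

\subsection{The Algorithm}

Let $Q$ be the smallest power of two with $Q\ge18Rm/\theta$, so that $Q=O(m)$. Put
\[
Q_i=Q^{2^i}\qquad\text{and}\qquad\beta=\frac RQ\le\frac{\theta}{18m}.
\]
Note that $Q_i^2=Q_{i-1}^4$. We define \emph{loss factors} $Z_i\ge1$ by $Z_0=1+3\beta$ and
\begin{equation}\label{eq:Z}
Z_i=1+\pi_i\,(Z_{i-1}^2-1)+3\beta^{2^i},\qquad\text{where }\pi_i=\begin{cases}\frac12+3\beta&\text{if }1\le i\le m,\\ 1&\text{if }i>m.\end{cases}
\end{equation}
We also define \emph{window lengths} $W_i=2^{\min\{i,m\}}Q^2$.

Repeatedly halving the interval $[k]$ of digit positions gives the \emph{blocks}. A block $I$ of \emph{height} $i$ has $2^i$ positions. The number of digit strings on $I$ is $p_I=\prod_{j\in I}r_j\le R^{2^i}$. An \emph{instance} on $I$ consists of
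\begin{itemize}
\item a set $U$ of nodes, all of which start in the same round,
\item a weighted set $F$ of edges of $G[U]$,
\item a weighted multiset $T$ of targets, whose owners lie in $U$ and whose values are strings on $I$, and
\item labels in $[\min\{K,Q_i^4\}]$ for the nodes of $U$, which differ on the endpoints of each edge of $F$.
\end{itemize}
At the start, each node knows the weights of its edges and targets, and the labels of its neighbors in $F$. It may learn the digits of its targets later, as Lemma~\ref{lem:time} will specify. Each node $v\in U$ outputs a string $\varphi(v)$ on $I$.

\begin{framed}
\noindent\textbf{Block Coloring Algorithm, run on an instance $(U,F,T)$ on a block $I$ of height $i$:}
\begin{enumerate}
\item Apply label reduction to $F$ with $P=Q_i$. Let $F'$ be the set of edges that are not dropped, and let $\psi$ denote the new labels.
\item If $i=0$, so that $I=\{j\}$, choose the digits in $[r_j]$ by a greedy sweep of $Q^2$ rounds on $F'$ and $T$. Each node announces its digit to all its neighbors in $G$. Stop.
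\item If $i>m$, all nodes of $U$ are early. If $1\le i\le m$, do the following.
\begin{enumerate}
\item On a copy of $\psi$ and $F'$, apply label reduction with $P=Q_{i-1},\dots,Q_0$ in turn, deleting the dropped edges from the copy. On the remaining edges, run a greedy sweep of $Q^2$ rounds with no targets and with the two values \emph{early} and \emph{late}.
\item For each edge of $F'$ between an early node $u$ and a late node $v$, create a target $(v,\varphi(u))$ of the same weight. Here $\varphi(u)$ is the string that $u$ will output on $I$.
\item The late nodes wait for $W_{i-1}$ rounds. The early nodes go on at once.
\end{enumerate}
\item Let $I_1$ and $I_2$ be the two halves of $I$. For each group $g\in\{\text{early},\text{late}\}$, let $F_g$ be the set of edges of $F'$ inside the group, and let $T_g$ consist of the old and new targets owned by its nodes. The group makes two recursive calls, both starting from the labels $\psi$.
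\begin{enumerate}
\item It runs the algorithm on $I_1$, with the edges $F_g$ and with the targets $T_g$ restricted to $I_1$. In this call the weights of edges, but not of targets, are multiplied by $Z_{i-1}$.
\item An edge of $F_g$ \emph{survives} if its endpoints chose the same string on $I_1$. A target $(v,x)\in T_g$ \emph{survives} if the string chosen by $v$ agrees with $x$ on $I_1$. The group runs the algorithm on $I_2$, with the surviving edges and the surviving targets restricted to $I_2$. In this call the weights are not multiplied.
\end{enumerate}
Each node outputs the concatenation of its two strings.
\end{enumerate}
\end{framed}

The recursive calls of the early group use nothing computed in those of the late group. Hence the targets in Step 3(b), and with them all outputs, are well defined. We bound the cost of the output first, and then show that all digits arrive in time.

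\subsection{The Cost of the Output}

\begin{lemma}\label{lem:cost}
For every instance on a block $I$ of height $i$, the output $\varphi$ satisfies
\[
p_I\cdot\cost(\varphi;F,T)\le Z_i\cdot c(F)+c(T).
\]
\end{lemma}

\begin{proof}
We use induction on $i$. By Lemma~\ref{lem:reduce}, even if all edges dropped in Step 1 become monochromatic, they contribute at most
\begin{equation}\label{eq:drop}
p_I\cdot\frac{3}{Q_i}\,c(F)\le3\beta^{2^i}c(F)
\end{equation}
to the left-hand side. For $i=0$, Lemma~\ref{lem:sweep} bounds the remaining contribution by $c(F')+c(T)$, and the claim follows.

Now let $i\ge1$ and write $Z=Z_{i-1}$. Fix a group $g$, and let $F_g^*$ and $T_g^*$ be its surviving edges and targets. With the weights used in Step 4(a), the cost of the first recursive call is exactly $Z\,c(F_g^*)+c(T_g^*)$. The induction hypothesis for the two calls therefore gives
\begin{align*}
p_{I_1}\cdot\big(Z\,c(F_g^*)+c(T_g^*)\big)&\le Z^2c(F_g)+c(T_g),\\
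p_{I_2}\cdot\cost(\varphi;F_g,T_g)&\le Z\,c(F_g^*)+c(T_g^*).
\end{align*}
Since $p_I=p_{I_1}p_{I_2}$, we get $p_I\cdot\cost(\varphi;F_g,T_g)\le Z^2c(F_g)+c(T_g)$.

Let $F''=F_{\text{early}}\cup F_{\text{late}}$. An edge of $F'\setminus F''$ is monochromatic exactly when the target created for it incurs its cost. Summing over the two groups thus yields
\begin{equation}\label{eq:groups}
p_I\cdot\cost(\varphi;F',T)\le Z^2c(F'')+c(F'\setminus F'')+c(T)=c(F')+(Z^2-1)\,c(F'')+c(T).
\end{equation}

We claim that $c(F'')\le\pi_i\,c(F')$. This is trivial for $i>m$. For $i\le m$, let $y$ be the weight deleted from the copy in Step 3(a). By Lemma~\ref{lem:reduce},
\[
y\le\sum_{h=0}^{i-1}\frac{3}{Q_h}\,c(F')\le\frac6Q\,c(F')\le6\beta\,c(F').
\]
By Lemma~\ref{lem:sweep}, at most half of the remaining weight lies inside the groups. Hence $c(F'')\le y+\frac12(c(F')-y)\le(\frac12+3\beta)\,c(F')$, as claimed. Substituting this into \eqref{eq:groups}, adding \eqref{eq:drop}, and using the definition \eqref{eq:Z} completes the induction.
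\end{proof}

\begin{lemma}\label{lem:Z}
We have $Z_M\le\exp(\theta k/2^m)$.
\end{lemma}

\begin{proof}
Write $z_i=Z_i-1$. We first show by induction that $z_i\le6\beta$ for $0\le i\le m$. We have $z_0=3\beta$. For $1\le i\le m$, equation \eqref{eq:Z} and the induction hypothesis give
\[
z_i=(1+6\beta)\Big(1+\frac{z_{i-1}}2\Big)z_{i-1}+3\beta^{2^i}\le e^{9\beta}z_{i-1}+3\beta^{2^i}.
\]
The same inequality holds at all smaller indices. Unrolling it, and using $\beta\le1/(18m)$, we obtain
\[
z_i\le e^{9\beta m}\sum_{h=0}^{i}3\beta^{2^h}\le e^{1/2}\cdot\frac{3\beta}{1-\beta}\le6\beta.
\]
For $i>m$ we have $Z_i=Z_{i-1}^2+3\beta^{2^i}$, and so $\ln Z_i\le2\ln Z_{i-1}+3\beta^{2^i}$. It follows that
\[
\ln Z_M\le2^{M-m}\Big(6\beta+\sum_{i>m}3\beta^{2^i}\Big)\le7\beta\cdot2^{M-m}\le\theta k/2^m.\qedhere
\]
\end{proof}

\subsection{The Schedule}

Within a call, \emph{time $t$} means the moment when $t$ rounds have passed since the call began. In a call of height $i\ge1$, let $a_i$ be the number of rounds in Steps 1 and 3(a), and let $b_i$ be the delay of the late group. That is,
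\[
(a_i,b_i)=\begin{cases}(1+i+Q^2,\;W_{i-1})&\text{if }1\le i\le m,\\ (1,\;0)&\text{if }i>m.\end{cases}
\]
In both cases, $W_i=W_{i-1}+b_i$. We allot exactly $t_i$ rounds to a call of height $i$, where
\[
t_0=1+Q^2\qquad\text{and}\qquad t_i=a_i+b_i+2t_{i-1}.
\]
A node that finishes sooner stays idle until these rounds are over. We number the positions of the block from $1$ to $2^i$, and give position $j$ a \emph{deadline} $s_i(j)$. We set $s_0(1)=1$ and, for $j\in[2^{i-1}]$,
\[
s_i(j)=a_i+s_{i-1}(j),\qquad s_i(2^{i-1}+j)=a_i+t_{i-1}+s_{i-1}(j).
\]
These recurrences give, by induction on $i$,
\begin{equation}\label{eq:fits}
s_i(j)+W_i\le t_i\qquad\text{for all }j\in[2^i].
\end{equation}

\begin{lemma}\label{lem:time}
Consider a call of height $i$. Suppose that, for each $j$, every node knows the $j$-th digits of its targets by time $s_i(j)$. Then the call can be executed in $t_i$ rounds, and the $j$-th output digit of every node is known to its neighbors by time $s_i(j)+W_i$.
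\end{lemma}

\begin{proof}
We use induction on $i$. For $i=0$, the label reduction takes the first round and does not use the targets. The sweep then runs from time $s_0(1)=1$ to time $1+Q^2=s_0(1)+W_0$.

Let $i\ge1$. Steps 1 and 3 do not use the digits of any target. The early group starts its two recursive calls at times $a_i$ and $a_i+t_{i-1}$. Measured from the start of the present call, the deadlines of these two calls are exactly the numbers $s_i(j)$. The early group has only old targets, so its deadlines are met. By the induction hypothesis, the $j$-th digit of each early node is known to its neighbors by time $s_i(j)+W_{i-1}$.

A late group exists only if $i\le m$, and its schedule is that of the early group shifted by $W_{i-1}$ rounds. It therefore needs the $j$-th digits of its targets by time $s_i(j)+W_{i-1}$. This holds for the old targets by assumption, and for the new targets by the previous paragraph. By the induction hypothesis, the $j$-th digit of each late node is known to its neighbors by time $s_i(j)+2W_{i-1}=s_i(j)+W_i$.

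For either group, we must also check that a node knows which of its edges and targets survive when the second recursive call begins. This requires the digits on $I_1$ of its targets and of its neighbors in the group. By \eqref{eq:fits} for height $i-1$, all of these have arrived by the end of the first recursive call. Finally, both groups finish by time $a_i+b_i+2t_{i-1}=t_i$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:recolor}]
The nodes first tell their neighbors their labels, their current colors, and whether they lie in $A$. We then run the Block Coloring Algorithm on the block $[k]$, with $U=A$ and with $F$ the edge set of $G[A]$. For each edge $uv$ with $v\in A$ and $u\notin A$, node $v$ gets a target of weight $c(uv)$ whose value is the color of $u$. The labels are in the required range because $K\le2^k\le Q_M^4$.

We begin with the number of rounds. All targets are known at the start, so Lemma~\ref{lem:time} applies. Dividing the recurrence for $t_i$ by $2^i$ and summing gives
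\[
\frac{t_M}{k}=t_0+\sum_{i=1}^M\frac{a_i}{2^i}+\sum_{i=1}^m\frac{W_{i-1}}{2^i}=O(Q^2)+\frac{mQ^2}{2}=O(m^3).
\]
In each round, a node executes at most one step of one label reduction or sweep. It sends a label from $[K]$, a digit, or its group, together with the name of the current block. This takes $O(\log n)$ bits. Weights are never sent, since each node can multiply the weights of its own edges by the known factors $Z_i$.

The weight of the monochromatic edges of $E_A$ equals $\cost(\varphi;F,T)$, and $c(F)+c(T)=c(E_A)$. The bound now follows from Lemmas~\ref{lem:cost} and~\ref{lem:Z}.
\end{proof}

\section{Coloring by Repeated Recoloring}\label{sec:coloring}

In this section, we prove the following statement and derive Theorems~\ref{thm:main} and~\ref{thm:degree} from it.

\begin{theorem}\label{thm:layered}
Fix $\eta\in(0,1]$. Given an $H$-partition with degree $d$ and size $\ell=O(\log n)$, and an integer $q\ge(1+\eta)d$, a proper $q$-coloring can be computed deterministically in $O(\tau\cdot\log^3(2\tau)\cdot\log n)$ rounds of \congest, where $\tau=\log q/\log(q/d)$.
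\end{theorem}

\paragraph{Algorithm Outline} There are two steps. The first uses the layers to compute weights under which the graph behaves as if its maximum degree were close to $d$. The second no longer looks at the layers. It repeatedly applies Theorem~\ref{thm:recolor} to the lighter endpoints of the monochromatic edges. Throughout the section, $\theta=1/\lceil12/\eta\rceil$.

\subsection{Step 1: Weights from the $H$-Partition}

\begin{framed}
\noindent\textbf{Weight Algorithm, run in round $i$ by each node $v\in H_i$:}
\begin{itemize}
\item Let $S(v)$ be the total weight of the neighbors of $v$ in $H_1\cup\dots\cup H_{i-1}$.
\item Set $w(v)=1+\lfloor S(v)/(\theta d)\rfloor$ and send it to all neighbors.
\end{itemize}
\end{framed}

We give each edge the weight of its lighter endpoint, $c(uv)=\min\{w(u),w(v)\}$.

\begin{lemma}\label{lem:weights}
The Weight Algorithm takes $\ell$ rounds of \congest and computes positive integer weights such that
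\begin{enumerate}[label=(\roman*)]
\item $w(V)\le n\,(1+1/\theta)^\ell=\poly(n)$, and
\item $\sum_{u:\,uv\in E}c(uv)\le(1+\theta)\,d\cdot w(v)$ for every node $v$.
\end{enumerate}
\end{lemma}

\begin{proof}
There is one round per layer, and by (i) each weight fits in a message.

For (i), let $Y_i=w(H_1\cup\dots\cup H_i)$, with $Y_0=0$. A node of an earlier layer has at most $d$ neighbors in $H_i$, so $\sum_{v\in H_i}S(v)\le d\,Y_{i-1}$. Therefore $Y_i\le(1+1/\theta)\,Y_{i-1}+|H_i|$, which implies (i).

For (ii), the edges from $v$ to earlier layers have total weight at most $S(v)\le\theta d\cdot w(v)$. There are at most $d$ other edges at $v$, and each has weight at most $w(v)$.
\end{proof}

\subsection{Step 2: Removing the Monochromatic Edges}

We compute a proper coloring with $K=O(d^2)$ labels by Lemma~\ref{lem:BE}. If $q\ge K$, we output it and are done. So assume that $q<K$, and note that $q\ge2$. Put
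\[
\sigma=\ln(q/d)\ge\ln(1+\eta)\ge\eta/2,
\]
so that $\tau=(\ln q)/\sigma\ge1$. We choose the parameters of Theorem~\ref{thm:recolor} as follows.

\paragraph{The Palette} Let $R=4/\theta$. Let $h\ge0$ be the least integer with $q/2^h\le R$, and put $r=\lfloor q/2^h\rfloor$ and $p=r\cdot2^h\le q$. If $h=0$, then $p=q$. Otherwise $q/2^h>R/2$, and so $p\ge(1-2/R)\,q$. In both cases,
\begin{equation}\label{eq:palette}
p\ge(1-\theta/2)\,q\ge e^{-\theta}q.
\end{equation}
Let $k=2^M$ be the least power of two with $k\ge2$ and $2^k\ge K$. Then $k=O(\log q)$. Since $2^h\le q<2^k$, we have $h+1\le k$. We can thus write the $p$ colors as strings of length $k$, with one digit in $[r]$, with $h$ digits in $[2]$, and with all other digits in $[1]$.

\paragraph{The Number of Levels with Delays} Let $m$ be the least element of $[M]$ with
\begin{equation}\label{eq:m}
k/2^m\le\max\{1,\sigma\}.
\end{equation}
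It exists because $M$ satisfies \eqref{eq:m}. If $m>1$, minimality gives $2^m<2k/\sigma=O(\tau)$. Hence $m=O(\log(2\tau))$.

\medskip
Initially all nodes have the same color. They then repeat the following phase.

\begin{framed}
\noindent\textbf{One Recoloring Phase:}
\begin{itemize}
\item A node $v$ joins the set $A$ if it has a neighbor $u$ of the same color such that $(w(v),\mathrm{ID}(v))$ is lexicographically smaller than $(w(u),\mathrm{ID}(u))$.
\item The nodes of $A$ choose new colors by Theorem~\ref{thm:recolor}, with the edge weights $c$. The other nodes keep their colors.
\end{itemize}
\end{framed}

The set $A$ is formed anew in each phase. In particular, a node with no monochromatic edge may have to change its color later, if a heavier neighbor takes that color. Let $\Phi$ denote the total weight of the monochromatic edges.

\begin{lemma}\label{lem:phase}
A phase takes $O(\log q\cdot\log^3(2\tau))$ rounds and multiplies $\Phi$ by at most $e^{-\sigma/2}$.
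\end{lemma}

\begin{proof}
The number of rounds is $O(km^3)$ by Theorem~\ref{thm:recolor}, which is the stated bound.

Let $\Phi$ and $\Phi'$ be the values before and after the phase. Each $v\in A$ is the lexicographically smaller endpoint of a monochromatic edge. That edge has weight $w(v)$, and different nodes of $A$ give different edges. Hence $w(A)\le\Phi$, and Lemma~\ref{lem:weights}(ii) gives
\[
c(E_A)\le(1+\theta)\,d\cdot w(A)\le e^{\theta}d\,\Phi.
\]
An edge outside $E_A$ is not monochromatic before the phase, and its endpoints keep their colors. So only edges of $E_A$ contribute to $\Phi'$. By Theorem~\ref{thm:recolor}, \eqref{eq:palette} and \eqref{eq:m},
\[
\Phi'\le\frac{\exp(\theta\max\{1,\sigma\})}{e^{-\theta}q}\cdot e^{\theta}d\,\Phi\le\exp\big(3\theta\max\{1,\sigma\}-\sigma\big)\,\Phi.
\]
Since $\max\{1,\sigma\}\le2\sigma/\eta$ and $\theta\le\eta/12$, the exponent is at most $-\sigma/2$.
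\end{proof}

\subsection{Putting the Steps Together}

\begin{proof}[Proof of Theorem~\ref{thm:layered}]
Computing the weights and the labels takes $O(\log n)$ rounds. By Lemma~\ref{lem:weights}, the initial value of $\Phi$ is at most $B=2dn(1+1/\theta)^\ell=\poly(n)$, a number that all nodes know. We run $\lfloor2\ln B/\sigma\rfloor+1$ phases. Since $\sigma\le\ln K=O(\log n)$, this is $O(\log n/\sigma)$ phases. By Lemma~\ref{lem:phase}, they take
\[
O\Big(\frac{\log n}{\sigma}\cdot\log q\cdot\log^3(2\tau)\Big)=O\big(\tau\cdot\log^3(2\tau)\cdot\log n\big)
\]
rounds in total, and afterwards $\Phi<1$. Every edge has weight at least $1$, so the coloring is proper. It uses at most $p\le q$ colors.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Use Lemma~\ref{lem:BE} to compute an $H$-partition with degree $d=\lfloor(2+\eta/2)\alpha\rfloor$. Then $q/d\ge(2+\eta)/(2+\eta/2)\ge1+\eta/5$, so Theorem~\ref{thm:layered} applies with $\eta/5$ in place of $\eta$. Moreover,
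\[
\ln(q/\alpha)\le\ln(q/d)+\ln(5/2)\le(1+10/\eta)\ln(q/d).
\]
Hence $\log q/\log(q/d)=O(\tau)$, which proves the general bound. For $q=\lceil3\alpha^{1+\eps}\rceil$ we have $\tau=1+\log\alpha/\log(q/\alpha)\le1+1/\eps$. For $q=\lceil(2+\eta)\alpha\rceil$ we have $\tau\le1+\log_2\alpha$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:degree}]
We may assume $\Delta\ge1$ and $\eta\le1$. The single layer $H_1=V$ is an $H$-partition with degree $\Delta$. Apply Theorem~\ref{thm:layered} with $q=\lceil2\Delta^{1+\eps}\rceil$, for which $\tau\le1+1/\eps$, or with $q=\lceil(1+\eta)\Delta\rceil$, for which $\tau=O(\log\Delta)$.
\end{proof}

\section{Coloring for High-Arboricity Graphs with Large Messages}\label{sec:high}

In this section, we prove Theorem~\ref{thm:local}. We split the graph into parts of arboricity $2^{\tO(\log^{2/3}n)}$ and color the parts in parallel, with disjoint palettes. The splitting follows the method of Ghaffari and Grunau~\cite{GG23}, in which each cluster of the following partition derandomizes its own choices.

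\begin{lemma}[Ghaffari and Grunau~\cite{GG23}]\label{lem:GG}
For every $\rho\le\log n$, there is a deterministic \local algorithm that, in $\tO(\rho^2\log n)$ rounds, partitions $V$ into clusters of strong diameter $O(\rho)$ such that each node has neighbors in at most $2^{\tO(\log n)/\rho}$ clusters.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
Let $\gamma=\eta/19$, and assume $n\ge2$. Compute an $H$-partition with degree $d=\lfloor(2+\gamma)\alpha\rfloor$, and let $N^+(v)$ be the set of neighbors of $v$ in its own layer and in later layers. Apply Lemma~\ref{lem:GG} with $\rho=\Theta(\log^{1/3}n)$. This takes $\tO(\log^{5/3}n)$ rounds, and each node has neighbors in at most $D=2^{\tO(\log^{2/3}n)}$ clusters. Put $\Lambda=\lceil6D\ln n/\gamma^2\rceil$.

If $d\le\Lambda$, then $\log\alpha=\tO(\log^{2/3}n)$, and Theorem~\ref{thm:main} gives the result. Otherwise, let $b=\lfloor d/\Lambda\rfloor\le n$ and $\mu=d/b$, so that $\Lambda\le\mu\le2\Lambda$. Each cluster $C$ assigns its nodes to parts $V_1,\dots,V_b$ so that, for every $v\in V$ and every $j\in[b]$,
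\begin{equation}\label{eq:split}
|N^+(v)\cap C\cap V_j|\le(1+\gamma)\frac{|N^+(v)\cap C|}{b}+\frac{6\ln n}{\gamma}.
\end{equation}
To see that such an assignment exists, choose one uniformly at random. The left-hand side $X$ is a sum of independent indicators, so $\mathbb{E}[(1+\gamma)^X]\le e^{\gamma\mathbb{E}X}\le(1+\gamma)^{(1+\gamma)\mathbb{E}X}$. By Markov's inequality, \eqref{eq:split} fails with probability at most $(1+\gamma)^{-6\ln n/\gamma}\le n^{-3}$. There are at most $n^2$ pairs $(v,j)$, so some assignment satisfies all the constraints. Only nodes $v$ with a neighbor in $C$ give nontrivial constraints. Hence one node of $C$ can collect them, find a valid assignment by exhaustive search, and distribute it, all in $O(\rho)$ rounds.

Summing \eqref{eq:split} over the at most $D$ clusters that meet $N^+(v)$ gives
\[
|N^+(v)\cap V_j|\le(1+\gamma)\mu+\frac{6D\ln n}{\gamma}\le(1+2\gamma)\mu.
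\]
So the layers induce on each graph $G[V_j]$ an $H$-partition with degree $d'=\lfloor(1+2\gamma)\mu\rfloor$. By Theorem~\ref{thm:layered}, we can color these graphs in parallel, each with its own $q'=\lceil(1+\gamma)d'\rceil$ colors. This takes $\tO(\log\Lambda)\cdot\log n=\tO(\log^{5/3}n)$ rounds. Since $\gamma\mu\ge1$, we have $q'\le(1+\gamma)(1+2\gamma)\mu+1\le(1+6\gamma)\mu$. The total number of colors is therefore
\[
b\,q'\le(1+6\gamma)(2+\gamma)\alpha\le(2+19\gamma)\alpha=(2+\eta)\alpha.\qedhere
\]
\end{proof}

\end{document}
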